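# Minimal dimensions of modules over quantum groups at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Each simple module over the De Concini–Kac quantum group at an odd $\ell$-th root of unity determines a conjugacy class $\mathcal O$. We determine exactly when every class carries a module of dimension $\ell^{\dim\mathcal O/2}$. This solves the quantum analogue of Humphreys' problem on small modules. We also prove the De Concini–Kac–Procesi divisibility conjecture for all good $\ell$, in particular for every odd $\ell$ in the classical types.

## 1. Results

Let $\mathfrak g$ be a complex simple Lie algebra with root system $\Phi$, root lattice $Q$ and weight lattice $\Lambda$. Fix a lattice $Q\subset M\subset\Lambda$, and let $G$ be the corresponding group, with maximal torus $T=\operatorname{Hom}(M,\mathbb C^*)$. Let $\zeta$ be a primitive $\ell$-th root of unity, where $\ell>1$ is odd, and prime to $3$ in type $G_2$.

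Call $\ell$ *good* if no bad prime of $\Phi$ divides it. This is automatic in the classical types. In the exceptional types it means $3\nmid\ell$, and also $5\nmid\ell$ for $E_8$.

Let $U$ be the De Concini–Kac algebra at $q=\zeta$, with generators $E_i,F_i,K_\mu$ ($\mu\in M$). The $\ell$-th powers of the root vectors and of the $K_\mu$ generate a central subalgebra $Z_0$, and there is a map $\pi:\operatorname{Spec}Z_0\to G$ [DKP]. For a character $\eta$ of $Z_0$, put $U_\eta=U/(\ker\eta)U$. Let $2d(\eta)$ be the dimension of the conjugacy class of $\pi(\eta)$. A $U_\eta$-module is *small* if its dimension is $\ell^{d(\eta)}$.

### Previous results

**Divisibility.** De Concini, Kac and Procesi conjectured in 1992 that $\ell^{d(\eta)}$ divides the dimension of every simple $U_\eta$-module. This was proved for regular classes, for spherical classes, and in type $A$ for prime $\ell$; see [DKP2], [CCC] and the references there. Kremnizer [Kr] gave an approach for unipotent classes.

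The best general result is Sevostyanov's [Se]. It covers all classes for $M=\Lambda$, under additional arithmetic conditions on $\ell$. The uniform range recorded in [CS] is $\gcd(\ell,n!)=1$ in types $A_n,B_n,C_n,D_n,E_n$, and $\gcd(\ell,6)=1$ in types $F_4,G_2$.

**Small modules.** For modular Lie algebras, their existence was Humphreys' conjecture, proved by Premet and Topley [PT]. Carnovale and Simion [CS] posed the quantum problem. Under coprimality assumptions they reduced it to rigid classes, and solved it for $\mathfrak{sl}_{n+1}$ with $\gcd(\ell,(n+1)!)=1$. They also settled the central classes, where small modules can fail to exist. Explicit modules were known for minimal classes in the classical types [CP]. I know of no general existence result for rigid classes.

### New results

**Theorem A.** Let $\ell$ be good and prime to $|\Lambda/M|$. Then $\ell^{d(\eta)}$ divides the dimension of every finite-dimensional $U_\eta$-module.

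**Theorem B.** All the algebras $U_\eta$ have small modules if and only if $\ell$ is good and prime to $|M/Q|$.

Thus, if $\ell$ is good, and prime to $n+1$ in type $A_n$, the minimal dimension of a simple $U_\eta$-module is exactly $\ell^{d(\eta)}$. Divisibility for bad $\ell$ in the exceptional types is not addressed here.

Theorem B follows from a finer statement. For $s\in T$ put
$$\Phi_s=\{\alpha\in\Phi:\alpha(s)=1\},\qquad Z_s=\{t\in T:\alpha(t)=1\text{ for all }\alpha\in\Phi_s\}.$$

**Theorem C.** Let the semisimple part of $\pi(\eta)$ be conjugate to $s\in T$.

1. If $\ell$ is good and $s$ is an $\ell$-th power in $Z_s$, then $U_\eta$ has a small module.
2. If $\pi(\eta)$ is semisimple, then, for good or bad $\ell$, a small module exists if and only if $s$ is an $\ell$-th power in $Z_s$.

### Method

Donin, Gurevich and Khoroshkin [DGK] quantize orbits of $\mathbb{CP}^n$ type by operators on $q$-deformed generalized Verma modules. Flatness is then automatic, and the parameters can be specialized. They exclude roots of unity.

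We apply their idea to arbitrary rigid classes, using subquotients of generalized Verma modules, and specialize at a root of unity. Flatness preserves the character, and the character determines the rank over $Z_0$. This produces small modules.

Integrality of the same kind of character gives Theorem A. That argument is related to Joseph's characteristic polynomials [Jo] and to the dimension polynomials of [BMR].

## 2. Preliminaries

### Quantum groups

Short roots have squared length $2$. Let $N\subset G$ be the maximal unipotent subgroup with the *negative* roots. The algebra $U$ is $Q$-graded, and the degrees of $Z_0$ lie in $\ell Q$. We use the following facts from [DKP, §§3–6] and [DP]; see [CS, §3] for general $M$.

* **(U1)** $U$ has PBW bases and is finite over $Z_0$. Its negative part $U^-$ is an iterated Ore extension, finite and free over $Z_0^-=\mathbb C[F_\alpha^\ell:\alpha>0]$.
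* **(U2)** The map $\pi$ is an étale covering of the big cell. It intertwines conjugation by $T_{\rm ad}$ with the action defined by the grading of $Z_0$ divided by $\ell$. Up to isomorphism, $U_\eta$ depends only on the class of $\pi(\eta)$.
* **(U3)** For $b\in T$, the subvariety $\{E_\alpha^\ell=0,\ K_\mu^\ell=\mu(b)\}$ maps isomorphically onto $Nb^2$. We identify the two, so that $\mathbb C[Nb^2]=Z_0^-$.
* **(U4)** The conjugation vector fields of the Chevalley generators, pulled back by $\pi$, extend to derivations of $U$. For the root $-\alpha_i$, an extension is $\lim_{q\to\zeta}(q-\zeta)^{-1}[E_i^\ell,\,\cdot\,]$, multiplied by a nonzero constant and a power of $K_{\alpha_i}^\ell$.

Taking commutators, the conjugation field of any root $\beta$ extends to a derivation $\delta_\beta$ of $U$ of degree $-\ell\beta$.

### Good primes

For a closed subsystem $\Sigma\subset\Phi$, the torsion of $Q/\mathbb Z\Sigma$ involves only bad primes, and primes bad for $\Sigma$ are bad for $\Phi$. The systems $\Phi$ and $\Phi^\vee$ have the same bad primes. A good prime exceeds every coefficient of the highest root. In an adjoint group, the component groups of unipotent centralizers have orders involving only bad primes. See [SS], [CM].

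### Graded modules

For a finite module over a positively graded affine domain, the dimension of the support is the pole order of the Hilbert series at $z=1$. The generic rank is the limit of the ratio of the Hilbert series of the module and of the ring. We write $f\sim g$ if $f/g\to1$ as $z\to1^-$.

A smooth closed homogeneous subvariety of a positively graded affine space is a coordinate subspace for suitable homogeneous coordinates.

**Lemma 1.** Let a unipotent group $R$ act on a positively graded affine space $Z$ with vertex $o$. Let $B$ be a finite graded $\mathbb C[Z]$-module. Suppose that for each vector field $\delta$ from $\operatorname{Lie}R$ there is an operator $\nabla$ on $B$ with $[\nabla,\varphi]=\delta(\varphi)$ for all $\varphi\in\mathbb C[Z]$. If $\dim\operatorname{supp}B\le\dim R\cdot o$, then $\operatorname{supp}B\subset R\cdot o$.

*Proof.* The annihilator of $B$ is $R$-stable. So each component of the support is $R$-stable and homogeneous, and hence contains the closed orbit $R\cdot o$. Compare dimensions. ∎

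### The quantum Darboux–Weinstein theorem

Let $\mathcal A$ be an $\hbar$-flat algebra with a torus action, such that $\mathcal A/\hbar$ is commutative and finitely generated. Its completion at a smooth fixed point $o$ is equivariantly isomorphic to $\widehat{\mathbb A}\,\widehat\otimes\,\mathcal W$.

Here $\widehat{\mathbb A}$ is the completed Weyl algebra on a stable complement to the kernel of the Poisson form at $o$. The algebra $\mathcal W$ is a flat quantization of a formal polydisc whose Poisson bracket vanishes at the origin. See [Lo1, §2]; the successive approximations in the proof can be made with homogeneous elements.

## 3. Geometry of a conjugacy class

In this section $G$ may also be a Levi subgroup. Let $su$ be a Jordan decomposition with $s\in T$, and let $2d$ be the dimension of its class. Put $H=C_G(s)^\circ$ and $\Psi=\Phi_s$.

By Bala–Carter theory, after conjugating in $H$, there is a cocharacter $\xi$ of $T$ such that $u$ is distinguished in the Levi subgroup $H^\xi$. We may choose an $\mathfrak{sl}_2$-triple $(x,\gamma,x')$ in $\operatorname{Lie}H^\xi$ with $u=\exp x'$ and $\gamma\in\operatorname{Lie}T$.

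Conjugating by the Weyl group, we arrange that $\Phi^+=\Phi_0\sqcup\Phi_1\sqcup\Phi_2$, where
$$\Phi_2=\{\alpha:\alpha(\xi)>0\},\qquad \Phi_1=\{\alpha:\alpha(\xi)=0,\ \alpha(\gamma)>0\},$$
and the roots in $\Phi_0$ vanish on $\xi$ and $\gamma$. Put $\Psi_i=\Psi\cap\Phi_i$, and let $N_i\subset N$ have roots $-\Phi_i$. There are projections, equivariant for conjugation by $TN$,
$$X=Ns\ \longrightarrow\ X_1=N_1N_0s\ \longrightarrow\ X_0=N_0s .$$

Let $Y\subset X_1$ be the preimage of the $N_0$-conjugacy class of $s$. It is smooth, closed, irreducible and $T$-stable. In the grading of $Z_0$,
$$\operatorname{ch}\mathbb C[Y]=\prod_{\alpha\in\Phi_1\cup(\Phi_0\setminus\Psi_0)}(1-e^{-\ell\alpha})^{-1}.\tag{1}$$

Let $P\subset H^\xi$ be the parabolic subgroup with roots $\pm\Psi_0$ and $-\Psi_1$. Put $Y_0=(N_1\cap H)s\subset Y$. Distinguished elements are even, so the $P$-class of $su$ is open in $Y_0$. By Richardson's theorem, it consists of the points of $Y_0$ whose $H^\xi$-class has maximal dimension.

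Let $b_j$ be the rank of $\operatorname{ad}x$ on the $\xi$-weight space of weight $j>0$ in $\operatorname{Lie}H$. Put
$$n_j=b_j+\#\{\alpha\in\Phi_2\setminus\Psi_2:\alpha(\xi)=j\}.$$

**Lemma 2.** There is a dense open $Y^\circ\subset Y$ with the following properties.

1. For any field $k\supset\mathbb C$, each point of $Y^\circ(k)$ is conjugate under $(N_1N_0)(k)$ to a $k$-point of the $P$-class of $su$.
2. For $g\in Y^\circ$, the $N_2$-class of $g$ is a smooth closed subvariety of $N_2g$. Its tangent space at $g$ has dimension $n_j$ in $\xi$-weight $-j$.

Moreover, $d=\dim Y+\sum_j n_j$.

*Proof.* Torsors under unipotent groups are trivial in characteristic zero. So a point of $Y(k)$ can be conjugated into $N_1(k)s$. Its semisimple part can then be conjugated to $s$ by $N_1(k)$, which moves the point into $Y_0(k)$. Taking for $Y^\circ$ the locus where the $G^\xi$-class has maximal dimension gives (1).

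The tangent space in (2) is $(1-\operatorname{Ad}g)\operatorname{Lie}N_2$, and $g$ is $G^\xi$-conjugate to $su$. The operator $1-\operatorname{Ad}(su)$ is invertible on the sum of the root spaces outside $\Psi$. On the weight spaces of weights $\pm j$ in $\operatorname{Lie}H$ it has rank $b_j$. This gives (2).

On $\operatorname{Lie}G^\xi$ the same operator has rank $2|(\Phi_0\cup\Phi_1)\setminus\Psi|+2|\Psi_1|=2\dim Y$. Its total rank is $2d$. ∎

## 4. Proof of Theorem A

Let $V\subset X$ be the closure of the union of the $N_2$-classes of the points of $Y$. It is irreducible, $T$-stable and of dimension $d$. Put $k=\mathbb C(V)$.

**Proposition 3.** If $\ell$ is good, then $\ell^d$ divides the $k$-dimension $r$ of any finite-dimensional module over $U^-\otimes_{\mathbb C[X]}k$.

*Proof.* Let $B$ be the $U^-$-submodule generated by a $k$-basis. It is a finite $\mathbb C[V]$-module of rank $r$.

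Order the nonnegative combinations of simple roots by height, and then lexicographically. Filter $B$ accordingly, with its generators in degree $0$. Then $\operatorname{gr}B$ is a finite $Q$-graded $U^-$-module, killed by the homogeneous ideal of $V$. Its rank over $\mathbb C[V]$ is still $r$, because the rank is determined by the growth of the height filtration.

By (U1), $\operatorname{gr}B$ has a finite graded free resolution over $U^-$. Hence
$$\kappa=\operatorname{ch}(\operatorname{gr}B)\prod_{\alpha>0}(1-e^{-\alpha})\in\mathbb Z[Q].$$
Expand the exponentials as power series. The lowest nonzero homogeneous term of $\kappa$ lies in $\operatorname{Sym}_{\mathbb Z}Q$. Indeed, up to a monomial factor, $\kappa$ is an integer polynomial in the $e^{-\alpha_i}-1$.

Let $c=|\Phi^+|-d$. Let $m_V\in\operatorname{Sym}^c_{\mathbb Z}Q$ be the multidegree of $V$ in $X$, with $F_\alpha^\ell$ given weight $\alpha$ [MS, Ch. 8]. By additivity of multidegrees, the lowest term of $\operatorname{ch}(\operatorname{gr}B)\prod_{\alpha>0}(1-e^{-\ell\alpha})$ is $r\ell^c m_V$. So the lowest term of $\kappa$ is
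$$r\,\ell^{-d}\,m_V\in\operatorname{Sym}_{\mathbb Z}Q .$$
It remains to show that $m_V\not\equiv0\pmod p$ for every good prime $p$.

The preimage $N_2Y$ of $Y$ in $X$ is smooth and homogeneous, with conormal weights $\Psi_0$. Thus $m_V=m'\prod_{\alpha\in\Psi_0}\alpha$, where $m'$ is the multidegree of $V$ in $N_2Y$.

Pass to the grading by $\overline Q=Q/\mathbb Z(\Phi_0\cup\Phi_1)$, in which $\mathbb C[Y]$ has degree zero. Localize a graded free resolution of $\mathbb C[V]$ over $\mathbb C[N_2Y]$ at the generic point of $Y$. This shows that the image of $m'$ in $\operatorname{Sym}\overline Q$ is the multidegree of the generic fibre of $V\to Y$.

That fibre is an $N_2$-class, so it is smooth and homogeneous. Its multidegree is therefore a product of images of roots from $\Phi_2$. The simple roots in $\Phi_2$ form a basis of $\overline Q$, and all root coefficients are smaller than $p$. So each factor is nonzero modulo $p$. Each $\alpha\in\Psi_0$ is also nonzero in $Q/pQ$. ∎

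Now let $S$ be a finite-dimensional $U_\eta$-module. By (U2) we may assume that $\eta$ is the point $su\in X$. For a field $k'\supset\mathbb C$, call a point of $X(k')$ *realized* if it is the $Z_0$-character of a $U\otimes k'$-module of $k'$-dimension $\dim S$. Write $\overline P$ for the image of $P$ in $G_{\rm ad}$.

**Lemma 4.** Suppose $\gcd(\ell,|\Lambda/M|)=1$. The realized points are stable under $N(k')$. Those in $Y_0(k')$ are stable under $\overline P(k')$.

*Proof.* For $\beta<0$, the derivation $\delta_\beta$ descends to $U\otimes_{Z_0}\mathbb C[X]$. It is locally nilpotent there, because it raises the height and the heights are bounded above.

For $\beta\in\Psi_0$, it descends to $U\otimes_{Z_0}\mathbb C[Y_0]$, because $Y_0$ is $P$-stable. This algebra has only finitely many degrees with a given value on $\gamma$. Since $\beta(\gamma)=0$, the derivation is again locally nilpotent.

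In both cases, twisting a module by the automorphisms $\exp(c\delta_\beta)$, $c\in k'$, moves its $Z_0$-character by the root subgroup of $\beta$.

It remains to treat $t\in T_{\rm ad}(k')=\operatorname{Hom}(Q,k'^*)$. The pairing of $M/\ell M$ with $Q/\ell Q$ is perfect. So the eigenspaces of the $K_\mu$ grade a realizing module $S'$ by $Q/\ell Q$. The algebra $R=k'[Q]/(e^{\ell\nu}-t(\nu):\nu\in Q)$ is also graded by $Q/\ell Q$, with one-dimensional components.

Let an element $y\in U$ of degree $\nu$ act on $\bigoplus_{\bar\nu}S'_{\bar\nu}\otimes R_{\bar\nu}$ by $y\otimes e^\nu$. This module has the same dimension as $S'$, and its $Z_0$-character is moved by $t$. The torus and the root subgroups generate $\overline P(k')$. ∎

*Proof of Theorem A.* Let $v\in X(k)$ be the generic point of $V$. It is $N_2(k)$-conjugate to its image in $Y^\circ(k)$, again because unipotent torsors are trivial. By Lemma 2 it is $N(k)$-conjugate to a $k$-point $v'$ of the $P$-class of $su$.

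The elements of $\overline P$ conjugating $su$ to $v'$ form a torsor over $k$ under $C=C_{\overline P}(u)$. This group is the full centralizer of $u$ in the image of $H^\xi$ in $G_{\rm ad}$. Since $u$ is distinguished, $C^\circ$ is solvable. By §2, applied to the centre and to the adjoint quotient of that image, $|C/C^\circ|$ involves only bad primes.

The induced $C/C^\circ$-torsor has a point over an extension $k'/k$ of degree dividing $|C/C^\circ|$. By Hilbert's Theorem 90 this point lifts to the $C$-torsor. So Lemma 4 shows that $v\in X(k')$ is realized.

Proposition 3 now gives $\ell^d\mid[k':k]\dim S$, and $[k':k]$ is prime to $\ell$. ∎

## 5. A highest weight module of multiplicity one

In §§5–6 and in Proposition 7 we replace $G$ by a standard Levi subgroup. We replace $U$ by the corresponding subalgebra, containing all the $K_\mu$. Facts (U1), (U3) and the negative-root part of (U4) restrict to it, through the projection of $N$ onto its Levi part.

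Keep the notation of §3, and assume:

> $(*)$ $\Psi$ has the same rank as $\Phi$, and $u$ is rigid in $H$.

Rigid means not induced from a proper Levi subgroup in the sense of [LS].

Let $\mathfrak h$ be the semisimple Lie algebra with root system $\Psi$. Let $A(\lambda)$ be its simple module of highest weight $\lambda-\rho_\Psi$. We normalize characters so that the highest weight contributes $1$. The *level* of a term $e^{-\nu}$ is $\nu(\xi)$.

**Proposition 5.** There is a weight $\lambda$ with the following properties.

1. $m\lambda\in\mathbb Z\Psi$ for a positive integer $m$ whose prime factors are $2$ or bad for $\Psi$.
2. Let $\chi_j$ be the level $j$ part of $\operatorname{ch}A(\lambda)$. Then $\chi_j\prod_{\alpha\in\Psi_1}(1-e^{-\alpha})$ is a Laurent polynomial. Its value $r_j$ at the identity satisfies
$$\sum_j r_jz^j\sim\prod_j(1-z^j)^{-b_j}.$$

*Proof.* Identify $\mathfrak h^*$ with $\mathfrak h$, and put $\mathfrak l=\mathfrak h^\xi$. Let $\mathbb O\subset\mathfrak h$ and $\mathbb O_{\mathfrak l}\subset\mathfrak l$ be the orbits of $x$. Let $\mathfrak u_i$ be the span of the root spaces of $\Psi_i$, and let $\mathfrak p$ be the standard parabolic subalgebra with nilradical $\mathfrak u_1\oplus\mathfrak u_2$.

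Every nilpotent orbit closure is the associated variety of a primitive ideal of multiplicity one. This is [Pr, Theorem A], which in the classical types rests on work of R. Brylinski and Losev. Apply it to each simple factor. We obtain an ideal $J\subset U(\mathfrak h)$ such that $\operatorname{Spec}\operatorname{gr}(U(\mathfrak h)/J)$ has support $\overline{\mathbb O}$ and is reduced along $\mathbb O$. On factors of type $A$, rigidity forces $x=0$, and we take the augmentation ideal.

*Step 1: restriction to $\mathfrak l$* (compare [Lo2]). Let $\mathrm{pr}:U(\mathfrak h)^\xi\to U(\mathfrak l)$ be the projection along $(U(\mathfrak h)\mathfrak u_2)^\xi$, and put $I=\mathrm{pr}(J^\xi)$. We claim that $\mathbb O_{\mathfrak l}$ is an open subscheme of $\operatorname{Spec}\operatorname{gr}(U(\mathfrak l)/I)$.

This scheme is contained in $\mathfrak l\cap\operatorname{Spec}\operatorname{gr}(U(\mathfrak h)/J)$. Near $x$, the latter is the $\xi$-fixed scheme of $\mathbb O$. It is smooth with tangent space $[\mathfrak l,x]$, so it agrees there with $\mathbb O_{\mathfrak l}$. By homogeneity, it suffices to show that $\operatorname{gr}I$ vanishes at $x$.

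The completion at $x$ of the Rees algebra of $U(\mathfrak h)/J$ is a completed Weyl algebra with $\xi$-homogeneous generators. Take its weight-zero part modulo the closed left ideal generated by the elements of positive weight. By normal ordering, the quotient is the completed Weyl algebra on the weight-zero generators. In particular it is $\hbar$-torsion free.

For $y\in J^\xi$, the homogenization of $\mathrm{pr}(y)$ maps to an element of this quotient killed by a power of $\hbar$. That element is therefore zero. Evaluating at the closed point shows that the symbol of $\mathrm{pr}(y)$ vanishes at $x$.

*Step 2: $I$ kills a generalized Verma module.* All simple factors of $\mathfrak l$ are classical. Indeed, the Bala–Carter labels of the rigid orbits in the exceptional algebras involve only types $A$ and $D$; see the lists in [Pr].

Distinguished orbits in the classical algebras have normal closures. In type $A$ this is Kostant's theorem. In types $B,C,D$ their partitions have distinct parts, whereas non-normality requires a degeneration of type (e), and so two equal parts [KP].

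Let $\mathcal P$ be the variety of parabolic subalgebras of $\mathfrak l$ conjugate to $\mathfrak p\cap\mathfrak l$. Since $x$ is even in $\mathfrak l$, the map $T^*\mathcal P\to\overline{\mathbb O}_{\mathfrak l}$ is birational. Therefore
$$\mathbb C[\overline{\mathbb O}_{\mathfrak l}]=\mathbb C[\mathbb O_{\mathfrak l}]=\mathbb C[T^*\mathcal P].$$

Let $\mathcal B$ be the algebra of sections over $\mathbb O_{\mathfrak l}$ of the microlocalization of $U(\mathfrak l)/I$. By Step 1, $\operatorname{gr}\mathcal B$ embeds in $\mathbb C[\mathbb O_{\mathfrak l}]$. It contains the image of $S(\mathfrak l)$, so it equals $\mathbb C[T^*\mathcal P]$.

By Losev's classification [Lo3, §3], every filtered quantization of $\mathbb C[T^*\mathcal P]$ is the algebra $\Gamma(\mathcal P,\mathcal D)$ of global sections of a sheaf of twisted differential operators. The two resulting maps from $[\mathfrak l,\mathfrak l]$ to $\mathcal B$ have the same symbols. They differ by a Lie algebra character, and so coincide. The centre of $\mathfrak l$ has zero symbol and maps to scalars.

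Consider the delta-function $\mathcal D$-module at the point $\mathfrak p\cap\mathfrak l$. It is an $\mathfrak l$-module induced from a character $\theta$ of $\mathfrak p\cap\mathfrak l$, and it is killed by $I$.

*Step 3: multiplicity one.* Extend $\theta$ by zero on $\mathfrak u_2$. Put $\Delta=U(\mathfrak h)\otimes_{U(\mathfrak p)}\mathbb C_\theta$ and $\Delta'=\Delta/J\Delta$. By Step 2, $J\Delta$ has no component of level $0$.

For the standard filtration, $\operatorname{gr}\Delta'=\mathbb C[Z]$. Here $Z$ is a $\mathfrak p$-stable closed subscheme of $\mathfrak u_1\oplus\mathfrak u_2$ on which $\operatorname{gr}J$ vanishes. The level $0$ part of $\mathbb C[Z]$ is $\mathbb C[\mathfrak u_1]$, so $Z\supset\mathfrak u_1$.

The fibre $Z_x$ of $Z\to\mathfrak u_1$ is a cone with vertex $x$. It contains the orbit $\exp(\mathfrak u_2)\cdot x$. Its tangent space at $x$ lies in $[\mathfrak h,x]\cap\mathfrak u_2=[\mathfrak u_2,x]$, which is the tangent space of that orbit. Hence $Z_x$ equals the orbit as a scheme, and its Hilbert series is $\prod_j(1-z^j)^{-b_j}$.

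Over the open orbit of $x$ in $\mathfrak u_1$, the scheme $Z$ is a homogeneous bundle with this fibre. So $\mathbb C[Z]\otimes_{\mathbb C[\mathfrak u_1]}\mathbb C(\mathfrak u_1)$ is a domain with the same Hilbert series.

Give the composition factors of $\Delta'$ the induced filtrations. The ranks of their associated graded modules over this domain add up to $1$. Let $A(\lambda)$ be the factor of rank $1$. Each level of $\operatorname{gr}A(\lambda)$ is finite over $\mathbb C[\mathfrak u_1]$, and $r_j$ is its generic rank. This proves (2).

*Step 4: denominators.* The normalized character of $A(\lambda)$ depends only on the set of $\lambda$-integral coroots and on the values of $\lambda$ on them [So]. Let $\Gamma\subset\mathbb Z\Psi^\vee$ be the saturation of the lattice they span. The index of that lattice in $\Gamma$ involves only bad primes, and hence so do the denominators of $\lambda|_\Gamma$.

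Keep $\lambda|_\Gamma$. On a complement of $\Gamma$, redefine $\lambda$ with values in $\mathbb Z[1/2]$ so that no new coroot becomes integral. This is possible because we only have to avoid a locally finite union of real hyperplanes. The character is unchanged.

On factors of type $A$ we still have $\lambda=\rho$. On the other factors, the index of the root lattice in the weight lattice involves only bad primes. This proves (1). ∎

## 6. Deformation to generic $q$

Let $a\in T$ satisfy $\{\alpha\in\Phi:\alpha(a)^2=1\}=\Psi$. For $a=1$ the next statement is known [EK].

**Proposition 6.** For $\lambda\in\mathbb Q\Psi$, the simple $U_q$-module $L$ of highest weight $K_\mu\mapsto\mu(a)q^{(\mu,\lambda-\rho)}$ has character
$$\operatorname{ch}L=\operatorname{ch}A(\lambda)\prod_{\alpha\in\Phi^+\setminus\Psi}(1-e^{-\alpha})^{-1}.\tag{2}$$

*Proof.* The weight multiplicities are ranks of Shapovalov matrices. So we may put $q=e^\hbar$, work over $\mathbb C((\hbar))$, and use only the $K_\mu$ with $\mu\in\mathbb Z\Phi$.

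Let $\mathcal A$ be the $\mathbb C[[\hbar]]$-algebra generated by these $K_\mu$ and the elements
$$\bar E_\alpha=(q_\alpha-q_\alpha^{-1})E_\alpha,\qquad \bar F_\alpha=(q_\alpha-q_\alpha^{-1})F_\alpha,\qquad q_\alpha=q^{(\alpha,\alpha)/2}.$$
It has a PBW basis and is commutative modulo $\hbar$ [DP, §12]. Complete it at the point $\bar E_\alpha=\bar F_\alpha=0$, $K_\mu=\mu(a)$. Put $k_\mu=\log(K_\mu/\mu(a))$. The Poisson bracket satisfies
$$\{\bar E_\alpha,\bar F_\alpha\}=(\alpha,\alpha)(K_\alpha-K_\alpha^{-1}),\qquad \{k_\mu,y\}=(\mu,\deg y)\,y.\tag{3}$$

*The completed algebra.* The Poisson form at our point pairs only opposite weights. By (3), its kernel is spanned by the differentials of the $k_\mu$ and of the $\bar E_\alpha,\bar F_\alpha$ with $\alpha\in\Psi$. Hence $\widehat{\mathcal A}=\widehat{\mathbb A}\,\widehat\otimes\,\mathcal W$, where the Weyl algebra $\mathbb A$ has one generator of each weight in $\Phi\setminus\Psi$.

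The maximal ideal $\mathfrak m$ of $\mathcal W$ is a Lie algebra under $\hbar^{-1}[\ ,\ ]$. Its quotient $\mathfrak m/(\mathfrak m^2+\mathbb C\hbar)$ is the above kernel with the linearized bracket. By (3), each pair of opposite root spaces in this quotient generates $\mathfrak{sl}_2$. Its radical therefore lies in the span of the $k_\mu$ and is central. Since $\Psi$ has full rank, the radical is zero. So the quotient is $\mathfrak h$.

Whitehead's lemma, applied successively modulo the powers of $\mathfrak m$, gives a $T$-equivariant Lie algebra lift $\mathfrak h\to\mathfrak m$. It extends to a map from the completed Rees algebra $\widehat U_\hbar(\mathfrak h)$ to $\mathcal W$. This map is an isomorphism modulo $\hbar$, and hence an isomorphism by flatness. Thus
$$\widehat{\mathcal A}\cong\widehat{\mathbb A}\,\widehat\otimes\,\widehat U_\hbar(\mathfrak h).$$

*The module.* Let $A$ be any highest weight $\mathfrak h$-module of highest weight $\lambda-\rho_\Psi$. Tensor its Rees module with the Fock module of $\mathbb A$, whose vacuum is killed by the generators of positive weight. Complete each weight space $\hbar$-adically, and call the result $\mathcal F$.

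The weight spaces of $\mathcal F$ are free of finite rank over $\mathbb C[[\hbar]]$. Elements of a fixed weight and of large Rees degree act on a given weight space by operators divisible by a large power of $\hbar$. So the homogeneous elements of $\widehat{\mathcal A}$ act on $\mathcal F$.

Submodules of finite $\mathbb C[[\hbar]]$-modules are closed. Hence the dense subalgebras $\mathcal A$ and $\mathbb A\otimes U_\hbar(\mathfrak h)$, taken over $\mathbb C[[\hbar]]$, induce the same operators between any two weight spaces. It follows that $\mathcal F[\hbar^{-1}]$ is a highest weight $U_q$-module, which is simple if $A$ is simple. For $A=A(\lambda)$ its character is the right side of (2).

*The highest weight.* It has the form $K_\mu\mapsto\mu(a)q^{(\mu,\phi(\lambda))}$. Here $\phi(\lambda)$ is a power series in $\hbar$ whose coefficients are polynomial in $\lambda$.

Take $\lambda$ regular, dominant and integral, and let $A$ be the Verma module. For each simple root $\beta$ of $\Psi$, the module $\mathcal F$ has a singular vector at depth $\nu=n\beta$, where $n=\langle\lambda,\beta^\vee\rangle$.

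The quantum Casimir operator [Lu, 6.1] acts at depth $\nu$ by $\nu(a)^2q^{2(\phi(\lambda)+\rho,\nu)-(\nu,\nu)}$. It acts on singular vectors by $1$. Since $\beta(a)^2=1$, we get $\langle\phi(\lambda)+\rho,\beta^\vee\rangle=n$.

As $\Psi$ has full rank, $\phi(\lambda)=\lambda-\rho$. By Zariski density this holds for every $\lambda$. ∎

## 7. Specialization and small modules

**Proposition 7.** Assume $(*)$, and let $s=t^\ell$ with $t\in Z_s$. Suppose that $\ell$ is good or that $u=1$. Then $U$ has a module of dimension $\ell^d$ whose $Z_0$-character is a point of $X$ conjugate to $su$.

*Proof. Step 1: a flat specialization.* Take $\lambda$ from Proposition 5. If $u=1$, take $\lambda=\rho_\Psi$. There is an $m$ prime to $\ell$ with $m(\lambda-\rho)\in Q$. Choose $a\in T$ with $a^2=t$; it satisfies the hypothesis of §6. The module $L$ of Proposition 6 is defined over $\mathbb C(v)$, where $v^m=q$.

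Choose an $\ell$-th root of unity $\zeta_0$ with $\zeta_0^m=\zeta$, and put $R=\mathbb C[v]_{(v-\zeta_0)}$. Let $L_R$ be the $R$-span of all monomials in the $F_i$ applied to the highest vector. It is stable under all the generators. Its weight spaces are finite and torsion free over $R$, and hence free.

So $\overline L=L_R/(v-\zeta_0)L_R$ is a highest weight $U$-module with character (2). On it $E_\alpha^\ell=0$ and $K_\mu^\ell=\mu(a^\ell)$. By (U1) and (U3), it is a finite $\mathbb C[X]$-module.

Since $E_i^\ell$ kills $\overline L$, the operator $(q-\zeta)^{-1}E_i^\ell$ preserves $L_R$ and acts on $\overline L$. Take commutators of these operators. By (U4) we obtain, for the conjugation field $\delta$ of each root vector of $\operatorname{Lie}N$, a homogeneous operator $\nabla$ on $\overline L$ with
$$[\nabla,\varphi]=\delta(\varphi),\qquad\varphi\in\mathbb C[X].\tag{4}$$

*Step 2: restriction to $Y$.* Consider the part of $\overline L$ whose degrees vanish on both $\xi$ and $\gamma$. It is finite over $\mathbb C[X_0]$, and it is stable under the operators $\nabla$ from $\operatorname{Lie}N_0$. By (2) and Proposition 5, its character is a Laurent polynomial divided by $\prod_{\alpha\in\Phi_0\setminus\Psi_0}(1-e^{-\alpha})$.

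By Lemma 1, its support lies in the $N_0$-class of $s$. This part generates $\overline L$ over $U$. So the ideal $\mathfrak a\subset\mathbb C[X]$ of $N_2Y$ acts nilpotently on $\overline L$.

Replace $\overline L$ by $\bigoplus_i\mathfrak a^i\overline L/\mathfrak a^{i+1}\overline L$. This is a $U$-module with the same character. It retains the operators (4), because $\mathfrak a$ is $N$-stable.

Each level is now a finite $\mathbb C[Y]$-module. Let $r'_j$ be the generic rank of level $j$. Divide its character by (1) and evaluate at the identity. Each of the $\dim Y$ factors $(1-e^{-\ell\alpha})/(1-e^{-\alpha})$ contributes $\ell$. Therefore
$$\sum_j r'_jz^j=\ell^{\dim Y}\,\frac{\sum_j r_jz^j}{\prod_{\alpha\in\Phi_2\setminus\Psi_2}(1-z^{\alpha(\xi)})}\ \sim\ \ell^{\dim Y}\prod_j(1-z^j)^{-n_j}.\tag{5}$$

*Step 3: the fibre.* Since $\mathbb C$ is uncountable, there is a point $g\in Y^\circ$ at which the fibre of level $j$ has dimension $r'_j$ for every $j$. Put $B=\overline L\otimes_{\mathbb C[Y]}\mathbb C_g$. This is a $U$-module, finite and graded over $\mathbb C[N_2g]$, with Hilbert series (5).

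The vector fields from $\operatorname{Lie}N_2$ kill $\mathbb C[X_1]$, so their operators $\nabla$ descend to $B$. By (5), the support of $B$ has dimension $\sum n_j$. By Lemmas 1 and 2, it is the $N_2$-class $\Omega$ of $g$.

Replace $B$ by its associated graded module for the ideal of $\Omega$. The Hilbert series of $\mathbb C[\Omega]$ is $\prod_j(1-z^{\ell j})^{-n_j}$. Comparing with (5), the generic rank of $B$ on $\Omega$ is
$$\ell^{\dim Y+\sum n_j}=\ell^d .$$
Its fibre at a general point of $\Omega$ is the required module. ∎

*Proof of existence in Theorem C.* Return to the original group $G$, and let $\pi(\eta)$ be conjugate to $su$. The class of $u$ in $H$ is induced from a rigid element $u'$ of a Levi subgroup $H'\supset T$. If $u=1$, then $H'=H$ and $u'=1$.

Let $G'$ be the Levi subgroup of $G$ whose roots are those in the rational span of the roots of $H'$. Then $C_{G'}(s)^\circ=H'$, and $(*)$ holds for $su'\in G'$. After Weyl conjugation, $G'$ is standard and its positive roots are as in §3. Write $N=N''\rtimes(N\cap G')$.

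Proposition 7 gives a module over the Levi subalgebra of $U$. It has dimension $\ell^{d'}$, where $2d'$ is the dimension of the $G'$-class of $su'$. Its central character is a point $g'$ of that class.

Let the remaining $E_i$ act by zero, and induce to $U$. By the PBW theorem, the result is free of rank $\ell^{d'+\dim N''}$ over $\mathbb C[N''g']$.

By the definition of induction, the class of $su$ meets $N''su'$. Since $G'$ normalizes $N''$, it also meets $N''g'$. Induction preserves the dimension of centralizers [LS], so $d(\eta)=d'+\dim N''$. The fibre of the induced module at a point of the class is therefore small. Now apply (U2). ∎

## 8. Necessity

*Proof of necessity in Theorem C(2).* We may take $\eta$ to be the point $s\in X$, so that all $E_\alpha^\ell$ and $F_\alpha^\ell$ vanish. Then $U_\eta$ is a finite-dimensional $Q$-graded algebra, and each simple module $S$ has a $Q$-grading. There is $\sigma\in T$ with $\sigma^\ell=s$ such that $K_\mu^2$ acts on $S_\nu$ by $\mu(\sigma)\zeta^{2(\mu,\nu)}$. We restrict $S$ to the quantum $\mathfrak{sl}_2$ of each positive root.

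For $\alpha\notin\Phi_s$ we have $K_\alpha^{2\ell}\ne1$, so every graded composition factor is a string of length $\ell$. Hence $\operatorname{ch}S$ is divisible by $D_\alpha=\sum_{|i|\le(\ell-1)/2}e^{i\alpha}$. These elements are pairwise coprime in $\mathbb Z[Q]$, so
$$\operatorname{ch}S=Df,\qquad D=\prod_{\alpha\in\Phi^+\setminus\Phi_s}D_\alpha,\qquad f=\sum_\nu f_\nu e^\nu\in\mathbb Z[Q].$$
In particular, $\dim S=\ell^{d(\eta)}\sum f_\nu$. A small module is therefore simple and has $\sum f_\nu=1$. Let $S$ be one.

For a positive root $\beta\in\Phi_s$, write $\beta(\sigma)=\zeta^{c(\beta,\beta)}$ with $c\in\mathbb Z$. Put $h(\nu)=c+\langle\nu,\beta^\vee\rangle$. A graded composition factor for $\beta$ is a string $\nu,\nu-\beta,\dots,\nu-n\beta$ with $n\equiv h(\nu)\pmod\ell$. So the image of $\operatorname{ch}S$ in $\mathbb Z[Q/\mathbb Z\ell\beta]$ is invariant under the affine reflection $\nu\mapsto\nu-h(\nu)\beta$.

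The element $D$ is invariant under the reflection $s_\beta$. It is not a zero divisor in this group ring, because every $\alpha\notin\Phi_s$ has infinite order in $Q/\mathbb Z\ell\beta$. Hence the image of $f$ is also invariant under the affine reflection.

That reflection changes the sign of $h$, and $\ell$ is odd. So $\sum f_\nu h(\nu)\equiv0\pmod\ell$. Put $\nu_0=\sum f_\nu\nu$. Since $\sum f_\nu=1$, we get $h(\nu_0)\equiv0\pmod\ell$.

Define $t\in T$ by $\mu(t)=\mu(\sigma)\zeta^{2(\mu,\nu_0)}$. Then $\beta(t)=1$ for all $\beta\in\Phi_s$, and $t^\ell=s$. ∎

*Proof of Theorem B.* Suppose $\ell$ is good and prime to $|M/Q|$. Then the torsion of $M/\mathbb Z\Phi_s$ has order prime to $\ell$. So every element of $Z_s$ is an $\ell$-th power in $Z_s$, and Theorem C(1) applies.

Conversely, let $p$ be a prime dividing $\ell$. If $p$ divides $|M/Q|$, choose a central $s$ that is not a $p$-th power in $Z(G)=Z_s$. This is the obstruction found in [CS].

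If $p$ is bad, it is the coefficient of some simple root $\alpha_j$ in the highest root. Choose $s$ with $\alpha_j(s)$ of order $p$ and $\alpha_i(s)=1$ for $i\ne j$. Then $\Phi_s$ contains the highest root and all $\alpha_i$ with $i\ne j$. Every $t\in Z_s$ therefore satisfies $\alpha_j(t)^p=1$, and so $t^\ell\ne s$.

In both cases, Theorem C(2) shows that the class of $s$ has no small module. ∎
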